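\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{alphatheorem}{Theorem}
\newtheorem{alphacorollary}[alphatheorem]{Corollary}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\kk}{\Bbbk}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
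\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bfu}{\mathbf u}
\newcommand{\IW}{{}^IW}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gmod}{gmod}

\begin{document}

\title[Level-rank duality for cyclotomic $q$-Schur categories]{Level-rank duality for cyclotomic $q$-Schur categories in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a level-rank Koszul duality for cyclotomic $q$-Schur algebras and their degenerate versions over a field of any characteristic. Blocks of Rouquier type of level $\ell$ at an $e$-th root of unity, and of level $e$ at an $\ell$-th root of unity, carry gradings with equivalent derived categories. The equivalence matches Weyl modules by transposing an abacus. Consequently every block has a derived generator whose Yoneda algebra is a block on the other side. The main new ingredient is a higher level quantum Satake equivalence, valid for all parameters: the cyclotomic $q$-Schur category is the polynomial part of a Whittaker quotient of singular Soergel bimodules for the $q$-deformed affine Cartan matrix.
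\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The goal}

The cyclotomic $q$-Schur algebras of Dipper--James--Mathas \cite{DJM98} were presented by webs with red strands by Shen--Song--Wang \cite{SSW25}, and their degenerate versions by Song--Wang \cite{SW24}. When the level is $\ell$ and $q^2$ has order $e$, their modules categorify a level $\ell$ Fock space of $\widehat{\mathfrak{sl}}_e$. These Fock spaces have a symmetry which exchanges $e$ and $\ell$ \cite{Ugl00}, and Chuang--Miyachi \cite{CM} conjectured that it comes from a Koszul duality. Over $\mathbb C$ this was proved in \cite{SVV14,RSVV16} (also see \cite{Los16,Web17}), using affine category $\mathcal O$ and Cherednik algebras. Those proofs do not apply in positive characteristic, where the algebras need not even be Koszul. Yet this is the case in which Schur algebras govern the modular representations of symmetric and finite general linear groups.

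We show that the duality holds in every characteristic, with no restriction on the level or on the defect of the block. To do so, we realize the webs of \cite{SSW25,SW24} as morphisms between Hecke operators, and the red strands as truncations of these operators.

\subsection{Abaci and blocks}\label{ss:abaci}

Let $\kk$ be a field. By a \emph{parameter} we mean a map $\sigma:\kk\to\kk$ with a base point $o$, of one of two kinds:
\[
\text{(quantum)}\quad \sigma(y)=q^2y,\ \ o=1;
\qquad\qquad
\text{(degenerate)}\quad \sigma(y)=y-1,\ \ o=0 .
\]
Here $q\in\kk^*$. The \emph{period} of $\sigma$ is its order. For $\bfu\in\kk^\ell$, let $\Sc_n(\sigma,\bfu)$ be the corresponding cyclotomic Schur algebra of rank $n$; see \S\ref{ss:statement}. Its Weyl modules $W^\la$ are indexed by the $\ell$-multipartitions of $n$.

Fix $e,\ell\ge1$. An \emph{abacus} is a finite set of beads $(h,j,i)\in\N\times[1,\ell]\times[1,e]$. We call $h$, $j$, $i$ the height, column and color of the bead. The abacus has \emph{type} $(\nu,\mu,d)$ if there are $\nu_j$ beads in column $j$, there are $\mu_i$ beads of color $i$, and the heights add up to $d$. With $N=\sum\nu_j=\sum\mu_i$, put
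\begin{equation}\label{eq:Q}
Q=2d+N-\frac1e\sum_j\nu_j^2-\frac1\ell\sum_i\mu_i^2+\frac{N^2}{e\ell}.
\end{equation}

Let $x_1>x_2>\cdots$ be the numbers $eh+i-1$ for the beads in column $j$, and let $\la^{(j)}$ be the partition whose conjugate has parts $x_r-\nu_j+r$. This attaches an $\ell$-multipartition $\la$ to the abacus. Exchanging columns and colors, we also obtain an $e$-multipartition $\la^\dagger$. The sizes $n=|\la|$ and $n^\dagger=|\la^\dagger|$ depend only on the type. \emph{Adding a layer} means raising all heights by one and filling height $0$. It changes none of $\la,\la^\dagger,Q$. After adding layers the type is \emph{ample}, meaning that $\nu_j\ge n+3$ and $\mu_i\ge n^\dagger+3$ for all $i,j$.

Let $\sigma$ have period $e$ and put $u_j=\sigma^{\nu_j-1}(o)$. The multipartitions $\la$ of a given ample type label the Weyl modules of a direct factor of $\Sc_n(\sigma,\bfu)$. We denote the basic algebra of this factor by $B_\sigma(\nu,\mu,d)$. Every block for which all $u_j$ lie in the orbit of $o$ occurs in such a factor.

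\subsection{Level-rank duality}

We write $(1)$ for the grading shift and $[1]$ for the homological shift.

\begin{alphatheorem}[\S\ref{ss:proofA}]\label{thm:A}
Let $\sigma,\sigma^\dagger$ be parameters over $\kk$ of periods $e,\ell$. Let $(\nu,\mu,d)$ be an ample type such that
\begin{equation}\label{eq:gaps}
\nu_{j+1}-\nu_j\ge eQ/2,\qquad \mu_{i+1}-\mu_i\ge \ell Q/2\qquad(1\le j<\ell,\ 1\le i<e).
\end{equation}
Then $B=B_\sigma(\nu,\mu,d)$ and $B^\dagger=B_{\sigma^\dagger}(\mu,\nu,d)$, and their Weyl modules, admit gradings for which there is a triangulated equivalence
\[
\Phi:D^b(\gmod B^\dagger)\longrightarrow D^b(\gmod B)
\]
with $\Phi(M(1))\cong\Phi(M)(-1)[1]$ and $\Phi(W^{\la^\dagger})\cong W^\la$. In particular,
\[
\Ext^m_{B^\dagger}\big(W^{\la^\dagger},W^{\ka^\dagger}(r)\big)\cong\Ext^{m+r}_{B}\big(W^{\la},W^{\ka}(-r)\big).
\]
\end{alphatheorem}

The first inequality in \eqref{eq:gaps} is no restriction on $B$, since $\bfu$ determines each $\nu_j$ only modulo $e$. The second one is a condition of Rouquier type; cf.\ \cite{Web24}. For $\ell=1$ the number $w=Q/2$ is the weight of the block and $\la^\dagger$ is the $e$-quotient of $\la$. In this case Theorem~\ref{thm:A} says that a Rouquier block of weight $w$ of a $q$-Schur algebra, or of a classical Schur algebra, is dual to the level $e$ cyclotomic Schur algebra of rank $w$ with $q=u_1=\dots=u_e=1$. This includes the case of non-abelian defect, $0<\operatorname{char}\kk\le w$.

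Combining Theorem~\ref{thm:A} with the derived equivalences of Chuang--Rouquier gives a statement about all blocks in which no grading appears.

\begin{alphacorollary}[\S\ref{ss:proofA}]\label{cor:B}
Let $\sigma,\sigma^\dagger$ be as above, and let $B$ be any block of $\Sc_n(\sigma,\bfu)$, where $u_1,\dots,u_\ell$ lie in the orbit of $o$. Then $D^b(B)$ has a generator $\mathbf T$ such that $\bigoplus_m\Hom(\mathbf T,\mathbf T[m])$ is Morita equivalent to a block of a level $e$ cyclotomic Schur algebra with parameter $\sigma^\dagger$.
\end{alphacorollary}

\subsection{A higher level Satake equivalence}

For parabolic subsets $I,J$ of the affine symmetric group we consider a category $\cP(I,J)$ of Soergel bimodules which are $J$-singular on the right and $I$-Whittaker (or antispherical) on the left. It depends on a deformation parameter of the Cartan matrix, and on one equivariant parameter for each factor of the Young subgroup $W_I$. These parameters become $q^2$ and $u_1,\dots,u_\ell$.

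\begin{alphatheorem}[Theorem~\ref{thm:satake}]\label{thm:C}
For every field $\kk$, every parameter $\sigma$ and every $\bfu\in\kk^\ell$, the additive Karoubi envelope of the degree $n$ part of the cyclotomic Schur category is equivalent to the degree $n$ polynomial part of $\cP_\kk(I,J_0)$. Here $J_0$ generates the finite symmetric group, and $W_I$ has $\ell$ factors of well separated sizes.
\end{alphatheorem}

There are no exceptional cases: $q^2=\pm1$, equal $u_j$ and $u_j=0$ are all allowed. Decomposing this equivalence at a root of unity leads to the categories $\cP(I,J)$ for smaller $J$. These define a finite-dimensional graded quasi-hereditary $\kk$-algebra $A(\nu,\mu,d)$ for every type. Such algebras take the place of the blocks of Cherednik category $\mathcal O$, and for them the duality needs no hypothesis like \eqref{eq:gaps}.

\begin{alphatheorem}[Theorems~\ref{thm:transpose} and \ref{thm:blocks}]\label{thm:D}
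Let $\kk$ be any field and let $(\nu,\mu,d)$ be a type with $N\ge3$.
\begin{enumerate}
\item There is an equivalence $D^b(\gmod A(\mu,\nu,d))\to D^b(\gmod A(\nu,\mu,d))$ which takes $(1)$ to $(-1)[1]$ and matches standard modules by transposing abaci.
\item If $\nu_1\ge n$ and $\nu_{j+1}-\nu_j\ge2n$ for all $j$, and $\sigma$ has period $e$, then $A(\nu,\mu,d)$ is Morita equivalent to the direct factor of $\Sc_n(\sigma,\bfu)$ given by this type. Standard modules correspond to Weyl modules.
\end{enumerate}
\end{alphatheorem}

All our gradings come from Soergel bimodules. We do not compare them with the quiver Schur gradings.

\subsection{Other works}

The closest earlier work is that of Elias--Losev \cite{EL17}, who relate modular cyclotomic Schur algebras to Soergel-theoretic categories by a uniqueness theorem for Fock space categorifications; also see \cite{RW18}. Theorem~\ref{thm:D}(2) is a form of their result. Our proof is different, and treats all periods, including $1$ and $2$, in the same way.

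The deformed Cartan matrix and the quantum Satake equivalence are due to Elias \cite{Eli17}; see \cite{ET26} for all ranks at generic $q$, and \cite{BGMRR19} for the Whittaker model of the usual Satake category. Theorem~\ref{thm:C} is a higher level counterpart of these. The formula in Lemma~\ref{lem:c} has the shape of the local intersection forms in \cite{Eli15}.

Our deepest input is the modular Koszul duality of Achar--Makisumi--Riche--Williamson \cite{AMRW19}. They also treat the case in which one of $I,J$ is empty. Section~\ref{sec:koszul} extends their argument, which rests on the behavior of tilting objects under pushforward \cite{BBM04}. The localization arguments in Proposition~\ref{prop:regular} and Theorem~\ref{thm:blocks} follow ideas of \cite{LW22} and \cite{LY20}, and Lemma~\ref{lem:scopes} is a version of Scopes' equivalences \cite{Sco91}. In level one, the relevance of polynomial functors over $\kk[x]/(x^p)$ to $p$-quotients was observed by Cha{\l}upnik \cite{Cha17}.

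\subsection{The organization}

In Section~\ref{sec:hecke} we construct the categories $\cP(I,J)$ and their standard objects. Theorem~\ref{thm:C} is proved in Section~\ref{sec:satake}. In Section~\ref{sec:koszul} we show that Koszul duality exchanges $I$ and $J$. In Section~\ref{sec:blocks} we pass to blocks and prove the remaining results.

\section{Singular Whittaker Hecke categories}\label{sec:hecke}

In this section we define the categories $\cP(I,J)$ and show that their standard and costandard objects are dual exceptional collections over any base ring.

\subsection{Soergel bimodules}

Fix $N\ge3$. Let $W$ be the group of bijections $w:\Z\to\Z$ with $w(b+N)=w(b)+N$. It is generated by the simple reflections $s_1,\dots,s_N$ and the shift $\omega:b\mapsto b+1$. We write $l$ for the length, with $l(\omega)=0$, and $\le$ for the Bruhat order. Every integer is uniquely of the form $b=i+Nh(b)$ with $1\le i\le N$, and we call $h(b)$ its \emph{height}. Put
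\[
\bA=\Z[t^{\pm1},\hbar],\qquad \sigma(y)=ty-\hbar,\qquad R=\bA[z_1,\dots,z_N],
\]
with $\hbar$ and the $z_i$ in degree $2$. Define $z_b$ for all $b\in\Z$ by $z_{b+N}=\sigma(z_b)$. Then $W$ acts faithfully on $R$ by $w(z_b)=z_{w(b)}$, with simple roots $\alpha_{s_i}=z_i-z_{i+1}$.

Let $R_w$ be the bimodule $R$ with right action twisted by $w$, and let $B_s=R\otimes_{R^s}R(1)$. We omit the sign $\otimes_R$. For a word $\underline w=s\cdots s'\omega^m$ put $B_{\underline w}=B_s\cdots B_{s'}R_{\omega^m}$. Let $\cH$ be the category of summands of sums of the $B_{\underline w}(n)$.

By Abe's theorem \cite{Abe21}, double leaves form an $R$-basis of the morphisms between the $B_{\underline w}$. (His rank two assumption holds because the rank two parabolic subgroups act by permuting variables.) The same is true after specializing $t$ and $\hbar$, provided morphisms are required to respect the generic decomposition of a bimodule into pieces indexed by $W$. Thus base change of $\cH$ gives Abe's category for the specialized realization.

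We use the Rouquier complexes $\Delta_s=[B_s\to R(1)]$ and $\nabla_s=[R(-1)\to B_s]$, with $B_s$ in degree $0$. They fit into distinguished triangles
\begin{equation}\label{eq:tri}
\Delta_s\to B_s\to R(1)\to,\qquad R(-1)\to B_s\to\nabla_s\to .
\end{equation}
The following standard facts reduce to computations for $\fS_3$ which are valid over $\Z$ \cite{Rou06,EK10}. The complexes $\Delta_s,\nabla_s$ are mutually inverse and satisfy the braid relations. Hence a reduced word $\underline w$ defines $\Delta_w$, $\nabla_w$ and a map $\can_w:\Delta_w\to B_{\underline w}\to\nabla_w$. On $\Delta_w$ and $\nabla_w$, right multiplication by $f\in R$ is homotopic to left multiplication by $w(f)$. Finally,
\begin{equation}\label{eq:slide}
\Delta_wB_s\cong B_{s'}\Delta_w,\qquad \nabla_wB_s\cong B_{s'}\nabla_w\qquad\text{if } ws=s'w>w .
\end{equation}
By \eqref{eq:tri}, the $\Delta_y$ with $y$ in a Bruhat ideal generate the same graded triangulated category as the $\nabla_y$. The cone of $\can_w$ lies in the category so attached to $\{y\mid y<w\}$.

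\subsection{Singular bimodules and Whittaker quotients}

Let $I,J$ be subsets of $J_0=\{s_1,\dots,s_{N-1}\}$. Let $W_I,W_J$ be the Young subgroups they generate, and let $l_J$ be the length of the longest element of $W_J$. Write $\pi=\pi_J$ for restriction of the right action to $R^J=R^{W_J}$, and put $\pi^*M=M\otimes_{R^J}R(l_J)$. Let $\cH^J$ be the category of summands of objects of $\pi\cH$.

Since $R^J\subset R$ is a Frobenius extension, $\pi$ has left adjoint $\pi^*(-l_J)$ and right adjoint $\pi^*(l_J)$. We have $\pi^*\pi M=MB_J$, where $B_J=\pi^*\pi R$ is a summand of the Bott--Samelson bimodule of the longest element of $W_J$. For $s\in J$, the decomposition $\pi B_s\cong\pi R(1)\oplus\pi R(-1)$ gives
\begin{equation}\label{eq:push}
\pi(X\Delta_s)\cong\pi X(-1),\qquad \pi(X\nabla_s)\cong\pi X(1),
\end{equation}
and identifies $\pi(X\,\can_s)$ with right multiplication by $\pm\alpha_s$ on $X$.

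\begin{definition}
The category $\cH^{I,J}$ is the quotient of $\cH^J$ by the morphisms which factor through a sum of objects $B_sM$, with $s\in I$ and $M\in\cH^J$.
\end{definition}

Via the left action, $\cH^{I,J}$ is linear over $R_I=R/(\alpha_s\mid s\in I)$. The functors $\pi,\pi^*$ and their adjunctions descend to the quotients, and so does the right action of $\cH$ when $J=\emptyset$. Put $\sh1=(-1)[1]$. In $K^b(\cH^{I,J})$ we have
\begin{equation}\label{eq:whit}
\Delta_sX\cong X\sh{-1},\qquad\nabla_sX\cong X\sh1\qquad(s\in I,\ X\in K^b(\cH^J)).
\end{equation}

\subsection{Standard objects}

We write $\Hom^\bullet$ for the sum of the Hom-spaces over all grading and homological shifts. An object is \emph{$\Delta$-filtered} if it is an iterated extension of grading shifts of standard objects, with no homological shifts. We define \emph{$\nabla$-filtered} similarly. For $J=\emptyset$ the standard and costandard objects are the $\Delta_x$ and $\nabla_x$ with $x$ in the set $\IW$ of minimal representatives of $W_I\backslash W$.

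\begin{proposition}\label{prop:regular}
In $K^b(\cH^{I,\emptyset})$ every $B_{\underline w}$ is $\Delta$-filtered and $\nabla$-filtered. For $x,y\in\IW$, the module $\Hom^\bullet(\Delta_x,\nabla_y)$ is zero if $x\ne y$, and is free over $R_I$ with basis $\can_x$ if $x=y$.
\end{proposition}

\begin{proof}
Let $x\in\IW$. If $xs\notin\IW$, then $xs=s'x>x$ with $s'\in I$, so that $\nabla_xB_s=0$ and $\nabla_x\nabla_s\cong\nabla_x\sh1$ by \eqref{eq:slide} and \eqref{eq:whit}. Otherwise \eqref{eq:tri} shows that $\nabla_xB_s$ is an extension of grading shifts of $\nabla_x$ and $\nabla_{xs}$. The same holds for $\Delta$, and the first claim follows.

Consider next $x=1$. Any map $B_sM\to R$ is the composite of a map $B_sM\to B_s$ with the multiplication $B_s\to R$. Hence any composite $R\to B_sM\to R$ lies in $\alpha_sR$, and $\End^\bullet(R)=R_I$.

Let $y\ne1$, and assume that $\Hom^\bullet(R,\nabla_z)=0$ for all $z\in\IW$ with $1\neq z<y$. For a reduced word $\underline y$, the first paragraph gives a triangle $B'\to B_{\underline y}\to\nabla_y\to$ with $B'$ filtered by shifts of $\nabla_z$, $z<y$. If $\nabla_1$ occurs $m$ times, then $\Hom^\bullet(R,B')$ is free of rank $m$ and lies in homological degree $0$. It suffices to prove that
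\[
\theta:\Hom^\bullet(R,B')\longrightarrow\Hom^\bullet(R,B_{\underline y})
\]
is bijective. Since $\underline y$ is reduced, every light leaf $R\to B_{\underline y}$ has a dot at the first letter omitted by its subexpression. It therefore becomes null-homotopic in $\nabla_y$, and $\theta$ is surjective.

Now localize at the prime ideal $(\alpha_s\mid s\in I)$. For $z\in\IW$ we have $R_zB_s\cong B_{s'}R_z$ with $s'\in I$ if $zs\notin\IW$. Otherwise $z(\alpha_s)$ becomes a unit, and $R_zB_s\cong R_z\oplus R_{zs}$. This is the recursion of the first paragraph, so the localization of $B_{\underline y}$ has $R^{\oplus m}$ as a summand. As $\End^\bullet(R)=R_I$, the target of $\theta$ has rank at least $m$. Thus $\theta$ is injective.

Twisting by $\omega$ settles all $x$ of length $0$. If $x'=xs<x$, then $x'\in\IW$ and
\[
\Hom^\bullet(\Delta_x,\nabla_y)=\Hom^\bullet(\Delta_{x'},\nabla_y\nabla_s).
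\]
We use induction on $l(x)$. If $ys>y$, then $\nabla_y\nabla_s$ is either $\nabla_{ys}$ with $ys\in\IW$ and $ys\ne x'$, or $\nabla_y\sh1$ with $y\ne x'$. So the space vanishes. If $ys<y$, then $y\ne x'$. The cone of $\nabla_{ys}\cong\nabla_y\Delta_s\to\nabla_y\nabla_s$ is built from shifts of $\nabla_y$, so the space equals $\Hom^\bullet(\Delta_{x'},\nabla_{ys})$. This gives the stated ranks.

Finally, the cone of $\can_x$ is built from lower standard objects. Hence $\can_x$ induces an isomorphism $\End^\bullet(\nabla_x)\to\Hom^\bullet(\Delta_x,\nabla_x)$, and it is a basis.
\end{proof}

Take $I=\emptyset$ and $u\in W_J$. Adjunction and \eqref{eq:push} show that $\Hom^\bullet(B_J,\nabla_u)$ and $\Hom^\bullet(\Delta_u,B_J)$ are free of rank one. More precisely,
\begin{equation}\label{eq:BJ}
B_J\text{ is filtered by the }\Delta_u(l_J-l(u)),\text{ and by the }\nabla_u(l(u)-l_J),\qquad u\in W_J .
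\end{equation}

A \emph{label} is a double coset $\la=W_IwW_J$ with $W_I\cap wW_Jw^{-1}=1$. Labels are ordered by the Bruhat order of their minimal elements. If $w$ is the minimal element of $\la$, we put
\[
\Delta_\la=\pi\Delta_w,\qquad\nabla_\la=\pi\nabla_w,\qquad\can_\la=\pi\,\can_w .
\]

\begin{proposition}\label{prop:singular}
Let $v\in\IW$, and write $v=wu$ with $u\in W_J$ and $w$ minimal in $\la=W_IvW_J$. If $\la$ is a label, then $\pi\Delta_v\cong\Delta_\la(-l(u))$ and $\pi\nabla_v\cong\nabla_\la(l(u))$. Otherwise both vanish. For labels $\la,\ka$, the module $\Hom^\bullet(\Delta_\la,\nabla_\ka)$ is zero if $\la\ne\ka$, and is free over $R_I$ with basis $\can_\la$ if $\la=\ka$.
\end{proposition}

\begin{proof}
The isomorphisms follow from \eqref{eq:push}. If $\la$ is not a label, then $ws=s'w$ for some $s\in J$ and $s'\in I$. So $\pi\Delta_w(1)$ is a summand of $\pi(\Delta_wB_s)=0$, and likewise for $\nabla$. If $\la$ is a label, then $wW_J\subset\IW$. The last claim now follows from adjunction, \eqref{eq:BJ} and Proposition~\ref{prop:regular}.
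\end{proof}

It follows that the Hom-spaces between the $\pi B_{\underline w}$ in $\cH^{I,J}$ are free over $R_I$. Therefore both propositions remain true after any base change.

\subsection{Specializations}

For a commutative $R_I$-algebra $\cO$, let $\cP_\cO(I,J)$ be the Karoubi envelope of $\cO\otimes_{R_I}\cH^{I,J}$, and let $\cD_\cO(I,J)$ be its bounded homotopy category. The grading is forgotten unless $\cO$ is graded. For a finite ideal $\Omega$ of labels, let $\cD_\Omega$ be the subcategory generated by the $\Delta_\la$ with $\la\in\Omega$, and put $\cP_\Omega=\cP_\cO(I,J)\cap\cD_\Omega$.

\begin{lemma}\label{lem:hw}
Let $\cO$ be a field or a complete regular local ring.
\begin{enumerate}
\item The objects of $\cP_\Omega$ are the objects of $\cD_\Omega$ which are both $\Delta$-filtered and $\nabla$-filtered. Up to shift there is one indecomposable $E_\la$ for each $\la\in\Omega$. It is isomorphic to $\Delta_\la$ modulo lower labels.
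\item Put $E=\bigoplus_{\la\in\Omega}E_\la$. The algebra $A_\Omega=\End^\bullet(E)$ is split quasi-hereditary for the opposite order, with standard modules $\Hom^\bullet(E,\nabla_\la)$. Its bounded derived category is $\cD_\Omega$.
\item $\cD_\Omega$ is also the bounded derived category of a highest weight category $\cC_\Omega$ with standard, costandard and tilting objects $\Delta_\la,\nabla_\la,E_\la$. An $\cO$-linear functor between categories $\cP_\Omega$ whose extension to complexes preserves both kinds of filtered objects is exact on the categories $\cC_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are standard consequences of Proposition~\ref{prop:singular}; cf.\ \cite[\S3]{AR16} and \cite[\S4.1]{Rou08}. If $X$ is $\Delta$-filtered and $Y$ is $\nabla$-filtered, then $\Hom^\bullet(X,Y)$ lies in homological degree $0$ and has a filtration with subquotients
\begin{equation}\label{eq:cell}
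\Hom^\bullet(X,\nabla_\la)\otimes_\cO\Hom^\bullet(\Delta_\la,Y).
\end{equation}
Ringel's lifting argument shows that an indecomposable object with both filtrations is determined by a maximal label occurring in it. The objects $\pi B_{\underline w}$ provide one for each label. This gives (1), and the $\nabla$-filtrations of the $E_\la$ give (2). The category in (3) is the Ringel dual. Its aisles are generated by the $\Delta_\la[m]$ and by the $\nabla_\la\otimes^L_\cO V[-m]$, for $m\ge0$ and finitely generated $\cO$-modules $V$. The exactness follows.
\end{proof}

We shall describe labels by beads. Let $W_I=\fS_{\nu_1}\times\dots\times\fS_{\nu_\ell}$. The \emph{beads} of $w\in W$ are $w(1),\dots,w(N)$. The \emph{column} of a bead $i+Nh$ is the index $j$ of the factor of $W_I$ which contains $i$. A double coset is determined by recording, for each bead $w(r)$, its height, its column, and the factor of $W_J$ containing $r$. It is a label exactly when these triples are distinct. Comparable elements have the same total height, and by \cite[Theorem 8.3.7]{BB05} each function
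\begin{equation}\label{eq:eta}
\eta_h(w)=\sum_{r=1}^N\max\big(h(w(r))-h,\,0\big)\qquad(h\in\Z)
\end{equation}
is order preserving. A label is \emph{polynomial} if no bead has negative height, that is, if $\eta_0$ equals the total height. Hence the polynomial labels of a given total height form a finite ideal.

\section{A higher level quantum Satake equivalence}\label{sec:satake}

In this section we identify the cyclotomic Schur categories with the polynomial parts of the categories $\cP(I,J_0)$.

\subsection{The statement}\label{ss:statement}

In the quantum case let $\cZ=\Z[q^{\pm1},u_1,\dots,u_\ell]$, with $t=q^2$ and $\hbar=0$. In the degenerate case let $\cZ=\Z[u_1,\dots,u_\ell]$, with $t=\hbar=1$. The (degenerate) affine Hecke algebra acts faithfully on polynomials in $X_1,\dots,X_n$ by
\begin{equation}\label{eq:T}
T_r=\big(X_r-\sigma^{-1}(X_{r+1})\big)\partial_r-1,
\end{equation}
where $\partial_r$ is the divided difference operator. In the quantum case $T_r$ is the element $q^{-1}H_r$ of \cite{SSW25}. Let $H$ be the quotient of the algebra generated by the $T_r$ and $X_r$ by the relation $\prod_j(X_1-u_j)=0$. The node in row $a$ and column $r$ of component $j$ has residue $\sigma^{a-r}(u_j)$.

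For a strict $\ell$-multicomposition $\ba$ of $n$, put
\[
m_\ba=u_\ba^+\sum_{w\in\fS_\ba}T_w,\qquad
u^+_\ba=\prod_{k=2}^\ell\ \prod_{r\le|\ba^{(1)}|+\dots+|\ba^{(k-1)}|}(X_r-u_k).
\]
We regard the degree $n$ part of the cyclotomic Schur category as the category of right $H$-modules $m_\ba H$, as justified by \cite{SSW25,SW24}. Its path algebra is $\Sc_n(\sigma,\bfu)$. We use three known facts.
\begin{enumerate}
\item[(S1)] $m_\ba H$ is a $\cZ$-direct summand of $H$. The algebra $\Sc_n(\sigma,\bfu)$ is split quasi-hereditary, and its cellular basis is compatible with base change \cite[\S\S4, 6]{DJM98}, \cite[\S6]{AMR06}.
\item[(S2)] The morphisms are generated by merges, splits, traverse-ups and traverse-downs. Indeed, the cellular basis is expressed through these and the crossings in \cite[\S5]{SSW25} and \cite[Theorem D]{SW24}, and crossings are linear combinations of composites of merges and splits. The expressions are polynomial identities in $\bfu$, so they hold over $\cZ$.
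\item[(S3)] Up to a unit, the Gram determinant of the Specht module $S^\la$ is a product $\prod\gamma_\ft$ over the standard $\la$-tableaux. For the row-reading tableau $\ft^\la$, a node of residue $y$ in column $r$ of component $j$ contributes the factor $(1+t+\dots+t^{r-1})\prod_{k>j}(y-u_k)$ to $\gamma_{\ft^\la}$. If $\fs\rhd\ft=\fs(r,r+1)$, and $r,r+1$ have residues $y,y'$, then
\[
\gamma_\ft/\gamma_\fs=\frac{(\sigma(y)-y')(y-\sigma(y'))}{(y-y')^2}.
\]
See \cite[(3.17)--(3.19)]{JM00}, \cite[\S3]{Mat04} and \cite[\S6]{AMR06}.
\end{enumerate}

Call $\nu=(\nu_1,\dots,\nu_\ell)$ \emph{separated} if $\nu_1\ge n$ and $\nu_{j+1}-\nu_j\ge2n$ for all $j$. Fix such a $\nu$ with $N=\sum\nu_j\ge3$. Let $W_I=\fS_{\nu_1}\times\dots\times\fS_{\nu_\ell}$ and $J=J_0$. We make $\cZ$ an $R_I$-algebra by requiring that
\[
z_b\longmapsto\sigma^{h(b)+1-\nu_j}(u_j)\qquad\text{for $b$ in column $j$.}
\]
To a multipartition $\la$ of $m\le n$ we attach the label whose beads in column $j$ have heights $(\la^{(j)})'_r+\nu_j-r$, for $1\le r\le\nu_j$. These labels form the ideal $\Omega(m)$ of polynomial labels of one total height. Adding a node to $\la$ replaces a bead $b$ by $b+N$, and the residue of that node is $z_b$.

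Let $\Omega(m)_j$ consist of the $\la\in\Omega(m)$ with $\la^{(k)}=\emptyset$ for all $k>j$. For $h=\nu_j+n-1$, the function \eqref{eq:eta} equals $\sum_{k>j}|\la^{(k)}|$ up to a constant. Hence $\Omega(m)_j$ is an ideal.

\begin{theorem}\label{thm:satake}
Let $\cZ\to\kk$ be any homomorphism to a field. Then $\Sc_n(\sigma,\bfu)$ is Morita equivalent to $A_{\Omega(n)}$, and $W^\la$ corresponds to the standard module with label $\la$. In particular, the additive Karoubi envelope of the degree $n$ part of the cyclotomic Schur category is $\cP_{\Omega(n)}$.
\end{theorem}

For the proof we work over the completion $\cO$ of the local ring of $\cZ$ at the kernel of $\cZ\to\kk$. Let $K$ be its field of fractions. Beads in different places have different values $z_b\in K$. The cone of $\Delta_x\,\can_s$ is the cone of multiplication by $x(\alpha_s)$ on $\Delta_x$. It follows that all $\can_x$ with $x\in\IW$, and all $\can_\la$, become invertible over $K$. So the categories become semisimple over $K$.

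\subsection{Webs as Hecke operators}

Let $\Lambda=R^{J_0}$. For $1\le a\le N$ let $\bF_a=R^{\fS_a\times\fS_{N-a}}$. We view it as a $\Lambda$-bimodule, with $f$ acting by $f$ on the left and by
\[
\omega^a(f)=f(\sigma z_1,\dots,\sigma z_a,z_{a+1},\dots,z_N)
\]
on the right. Put $F_a=-\otimes_\Lambda\bF_a$. Since $R$ is free over $\bF_a$,
\begin{equation}\label{eq:Fa}
\pi\big((\pi^*M)R_{\omega^a}\big)\cong(F_aM)^{\oplus a!(N-a)!}.
\end{equation}
So $F_a$ acts on $\cP_\cO(I,J_0)$. By \eqref{eq:BJ} and Proposition~\ref{prop:singular}, $F_a\Delta_\la$ is filtered by the $\Delta_\ka$, each occurring once, where $\ka$ runs over the labels obtained from $\la$ by raising a set $S$ of $a$ beads by one step. The same holds for $\nabla$. Symmetric polynomials in $z_1,\dots,z_a$ are endomorphisms of $F_a$, and they act on the subquotient $\Delta_\ka$ by evaluation at $(z_b)_{b\in S}$.

Let $(a_1,\dots,a_k)$ be a composition. The ring $\bF_{a_1}\otimes_\Lambda\dots\otimes_\Lambda\bF_{a_k}$ is free over $\Lambda$ on the left. It embeds in the ring of $R$-valued functions on \emph{paths} $(S_1,\dots,S_k)$, where $S_r\subset[1,N]$ has $a_r$ elements. Along a path we start from the tuple $(z_1,\dots,z_N)$, and at step $r$ we apply $\sigma$ to the entries indexed by $S_r$. The right action of $\Lambda$ is evaluation at the final tuple. Let the $r$-th group of variables $X$ take the values of the entries in $S_r$ just before step $r$. Then our ring is the image of $\Lambda[X_1,X_2,\dots]^{\fS_{a_1}\times\dots\times\fS_{a_k}}$.

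Define the \emph{merge} $\bF_a\otimes_\Lambda\bF_{a'}\to\bF_{a+a'}$ and the \emph{split} $\bF_{a+a'}\to\bF_a\otimes_\Lambda\bF_{a'}$ by
\[
f\longmapsto\sum_{w\in\fS_{a+a'}/\fS_a\times\fS_{a'}}w\Big(\frac{f}{\prod(X_r-X_{r'})}\Big),
\qquad
f\longmapsto f\prod\big(X_r-\sigma^{-1}(X_{r'})\big),
\]
both products being over $r\le a<r'\le a+a'$. The value of a merge at $S$ involves only the paths $(S_1,S_2)$ with $S=S_1\sqcup S_2$. The product in the split vanishes when $S_1\cap S_2\ne\emptyset$. Thus both maps are well defined and preserve final tuples, so they are bimodule maps.

On $\bF_1^{\otimes n}$, merging two adjacent factors and splitting them again is the operator $T_r+1$ of \eqref{eq:T}. So the affine Hecke algebra acts on $F_1^n$. Merging $a$ factors and splitting them again gives the usual formula for the symmetrizer,
\begin{equation}\label{eq:sym}
\prod_{r<r'}\big(X_r-\sigma^{-1}(X_{r'})\big)\,\partial_{w_0}=\sum_{w\in\fS_a}T_w .
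\end{equation}

Since $\Omega(0)=\{\emptyset\}$, we have $E_\emptyset=\Delta_\emptyset=\nabla_\emptyset$. Put $T=F_1^nE_\emptyset$. Over $K$, the multiplicity space of $\Delta_\la$ in $T$ has a basis indexed by the standard $\la$-tableaux, on which the $X_r$ act by residues. As $\End(T)$ is free over $\cO$, we obtain a homomorphism $H_\cO\to\End(T)$. The multiplicity spaces are the simple modules $S^\la_K$, so this homomorphism is bijective over $K$.

\subsection{Intersection forms}

Let $\phi:X\to Y$ be invertible over $K$, where $X$ is $\Delta$-filtered and $Y$ is $\nabla$-filtered. Let $\delta_\ka(\phi)\in K^*/\cO^*$ be the determinant of the pairing
\[
\Hom(\Delta_\ka,Y)\times\Hom(X,\nabla_\ka)\longrightarrow K\cdot\can_\ka,\qquad(f,g)\longmapsto g\phi^{-1}f .
\]
If a functor $F$ preserves both kinds of filtered objects, then
\begin{equation}\label{eq:chain}
\delta_\ka(F\phi)=\prod_\la\delta_\la(\phi)^{(F\Delta_\la:\Delta_\ka)}\,\delta_\ka(F\,\can_\la)^{(X:\Delta_\la)} .
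\end{equation}
Indeed, $\Hom(\Delta_\ka,FY)$ is filtered by the lattices $\Hom(\Delta_\ka,F\nabla_\la)\otimes\Hom(\Delta_\la,Y)$, and similarly for $\Hom(FX,\nabla_\ka)$. Over $K$ these filtrations split canonically, and the pairing is the direct sum of the tensor product pairings.

\begin{lemma}\label{lem:c}
If $\ka$ is obtained from $\la$ by raising the set of beads $S$, then
\[
c(\la,\ka):=\delta_\ka(F_a\,\can_\la)=\prod_{b\in S}\frac{\prod_{b'>b}(z_b-z_{b'})}{\prod_{b'>b+N}(\sigma(z_b)-z_{b'})},
\]
where $b'$ runs over the beads of $\la$ outside $S$.
\end{lemma}

\begin{proof}
For $v\in W$ let $D(v)=\prod_{1\le r<r'\le N}(z_{v(r)}-z_{v(r')})$. Let $\varepsilon(v)$ be the subproduct over the pairs with $v(r)>v(r')$. Let $w$ be the minimal element of $\la$, and let $v\in w\fS_N$. By \eqref{eq:push} we have $\pi\,\can_v=\varepsilon(v)\,\can_\la$ up to a unit.

By adjunction, $\Hom(\Delta_v,\pi^*\nabla_\la)$ is generated by $\pi^*\can_\la\circ\mathrm{unit}$, and $\Hom(\pi^*\Delta_\la,\nabla_v)$ is generated by $\mathrm{counit}\circ\pi^*\can_\la$. The composite $M\to\pi^*\pi M\to M$ is right multiplication by $D(1)$. Hence
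\[
\delta_v(\pi^*\can_\la)\,\can_v=\varepsilon(v)^{-1}\,\mathrm{counit}\circ\pi^*\pi\,\can_v\circ\mathrm{unit}=\frac{D(v)}{\varepsilon(v)}\,\can_v .
\]
Now \eqref{eq:Fa} and \eqref{eq:chain} give
\[
c(\la,\ka)^{a!(N-a)!}=\prod_v\frac{D(v)}{\varepsilon(v)\,\varepsilon(v\omega^a)},
\]
the product being over the $v\in w\fS_N$ with $\{v(1),\dots,v(a)\}=S$.

The beads of $v\omega^a$ are $v(a+1),\dots,v(N),v(1)+N,\dots,v(a)+N$, in this order. Note that $\sigma(y)-\sigma(y')=t(y-y')$. A pair of beads which are both in $S$, or both outside $S$, contributes its root with exponent $1$ for half of the $v$, and with exponent $-1$ for the others. A pair $b\in S$, $b'\notin S$ contributes the stated factor for every $v$. As $\cO$ is normal, we may extract the root.
\end{proof}

Suppose that $b\in S$ lies in column $j$ and that $\ka^{(k)}=\emptyset$ for some $k>j$. The beads in column $k$ then have heights $0,\dots,\nu_k-1$, and their contribution telescopes. Up to a unit,
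\begin{equation}\label{eq:empty}
\text{column $k$ contributes $z_b-u_k$ to the factor of $b$ in $c(\la,\ka)$.}
\end{equation}

\begin{proposition}\label{prop:AK}
The map $H_\cO\to\End(T)$ is an isomorphism.
\end{proposition}

\begin{proof}
It is an inclusion of orders in $\prod_\la\End(S^\la_K)$, so it suffices to compare discriminants. By the cellular basis, the discriminant of $H_\cO$ is the product over $\la$ of the $(2\dim S^\la)$-th powers of the Gram determinants. By \eqref{eq:cell}, the discriminant of $\End(T)$ is the same expression in the $\delta_\la(\mathrm{id}_T)$. By \eqref{eq:chain} we have $\delta_\la(\mathrm{id}_T)=\prod_\ft c_\ft$, where $c_\ft$ is the product of the numbers $c(-,-)$ along the chain of shapes of $\ft$. We check that the $c_\ft$ obey the rules in (S3), up to units.

Consider the step of $\ft^\la$ which adds a node of residue $y=z_b$ in column $r$ of $\la^{(j)}$. The beads in the columns before $j$ are smaller than $b$, since $\nu$ is separated. The columns after $j$ give $\prod_{k>j}(y-u_k)$ by \eqref{eq:empty}. The beads above $b$ in column $j$ have heights $h(b)+2,\dots,h(b)+r$. They give
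\[
\prod_{m=2}^r\frac{y-\sigma^m(y)}{\sigma(y)-\sigma^m(y)}=t^{1-r}\,\frac{y-\sigma^r(y)}{y-\sigma(y)}=t^{1-r}(1+t+\dots+t^{r-1}).
\]

If $\fs\rhd\ft=\fs(r,r+1)$, the two steps in question raise beads $b,b'$ with $b+N<b'$. The bead $b$ moves first in $\fs$ and second in $\ft$. The factors involving other beads are the same for both tableaux. The pair $b,b'$ contributes $(z_b-z_{b'})/(\sigma z_b-z_{b'})$ to $c_\fs$, and $(z_b-\sigma z_{b'})/(\sigma z_b-\sigma z_{b'})$ to $c_\ft$. The ratio is the one in (S3).
\end{proof}

\subsection{Red strands as truncations}

Let $\ba$ be a strict multicomposition of $m\le n$ with parts $a_1,\dots,a_k$. Define $T_\ba$ to be the image of the endomorphism $u^+_\ba$ of $F_{a_k}\cdots F_{a_1}E_\emptyset$ in the abelian category $\cC_{\Omega(m)}$.

\begin{proposition}\label{prop:red}
If the components of $\ba$ after the $j$-th are empty, then $T_\ba$ belongs to $\cP_{\Omega(m)_j}$.
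\end{proposition}

\begin{proof}
We use induction on $k$. We may assume that the last part $a=a_k$ lies in component $j$. Let $\ba^-$ be obtained by removing it, and put $Y=F_aT_{\ba^-}$. This object is tilting. Since $F_a$ is exact, $T_\ba$ is the image of the endomorphism
\[
g=\prod_{j'>j}\ \prod_{r=m-a+1}^m(X_r-u_{j'})
\]
of $Y$. The ideal $\Omega(m)_j$ determines a $\nabla$-filtered subobject $Y^!$ and a $\Delta$-filtered quotient $Y^*$ of $Y$. They are free over $\cO$, as is $Y/Y^!$, and the composite $\iota:Y^!\to Y^*$ is invertible over $K$.

A label which occurs in $Y$ and is not in $\Omega(m)_j$ is obtained by raising, among others, the top bead of a column $j'>j$. The value of that bead is $u_{j'}$. So $g$ vanishes on the corresponding summand of $K\otimes Y$, and therefore factors as
\[
Y\twoheadrightarrow Y^*\xrightarrow{\ \bar g\ }Y^!\hookrightarrow Y,\qquad\text{with }\bar g\iota=g|_{Y^!}.
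\]
It suffices to show that $\bar g$ is an isomorphism, for then $T_\ba$ has both filtrations. Since $Y^*$ and $Y^!$ are free of the same rank, we may check this after localizing at a prime $\fp\subset\cO$ of height one.

The eigenvalues of $g$ on $K\otimes Y^!$ are products of elements $\sigma^r(u_i)-u_{j'}$ with $i\le j<j'$. If $\fp$ contains no such element, then $g|_{Y^!}$ is invertible over $\cO_\fp$, and so is $\bar g$.

Otherwise $\fp\cap\cZ$ is generated by one such element, because $\cO$ is flat over $\cZ$. Then different places in the columns $1,\dots,j$ have different values $z_b$ modulo $\fp$. So the right action of $\Lambda$ separates the labels of $\Omega(m-a)_j$ modulo $\fp$, and also those of $\Omega(m)_j$. Consequently, over $\cO_\fp$, the maps $\can$ for these labels are invertible, and $T_{\ba^-}$ is a direct sum of objects $\Delta_\la=\nabla_\la$. As $g$ is an endomorphism of the functor $F_a$, we may replace $T_{\ba^-}$ by one such summand.

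Now $Y^!$ and $Y^*$ are both isomorphic to the sum of the $\Delta_\ka$, over the $\ka\in\Omega(m)_j$ obtained from $\la$ by raising a set $S$ of $a$ beads. On the summand $\Delta_\ka$, the map $\iota$ is $c(\la,\ka)$ up to a unit, by the definition of $c$. By \eqref{eq:empty}, the columns after $j$ contribute $\prod_{j'>j}\prod_{b\in S}(z_b-u_{j'})$ to $c(\la,\ka)$. This is the eigenvalue of $g$. All other factors in Lemma~\ref{lem:c} are units in $\cO_\fp$. Hence $\bar g$ is invertible over $\cO_\fp$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:satake}}

Let $\ba,\bb$ be strict multicompositions of $n$. Let $p_\ba:T\to T_\ba$ be the iterated merge followed by $u_\ba^+$, and let $i_\ba:T_\ba\to T$ be the inclusion followed by the iterated split. By \eqref{eq:sym} we have $i_\ba p_\ba=m_\ba$. A split followed by a merge is a nonzero scalar, so $p_\ba$ is surjective over $K$ and $i_\ba$ is injective. Thus $i_\ba$ identifies $K\otimes\Hom(T,T_\ba)$ with $m_\ba H_K$.

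A morphism $\phi:T_\ba\to T_\bb$ therefore induces a map $m_\ba H_K\to m_\bb H_K$, which determines $\phi$ and sends $m_\ba$ to $i_\bb\phi p_\ba$. By Proposition~\ref{prop:AK} and (S1), this element lies in
\[
H_\cO\cap m_\bb H_K=m_\bb H_\cO .
\]
We obtain a faithful functor $T_\ba\mapsto m_\ba H_\cO$.

Suppose $\bb$ is obtained from $\ba$ by merging two adjacent parts in one component. The corresponding merge and split commute with $u_\ba^+=u_\bb^+$, so they give maps between $T_\ba$ and $T_\bb$. These induce the map $m_\ba\mapsto m_\bb$ and the inclusion $m_\bb H_\cO\subset m_\ba H_\cO$.

Suppose instead that $\bb$ is obtained by moving the last part of a component into the next component. Then $u_\ba^+=fu_\bb^+$ for a polynomial $f$. The inclusion $T_\ba\subset T_\bb$ and the map $f:T_\bb\to T_\ba$ induce the inclusion $m_\ba H_\cO\subset m_\bb H_\cO$ and the map $m_\bb\mapsto m_\ba$. Up to units, we have found all the generators in (S2). So the functor is full.

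By Proposition~\ref{prop:red}, the category of projective modules over the Schur algebra now embeds fully in $\cP_{\Omega(n)}$. Both categories have one indecomposable object for each multipartition of $n$, so the embedding is an equivalence.

Over $K$ it preserves the labels of simple modules, since these are read off from the $H_K$-modules $S^\la_K$. The matrix of multiplicities of these simple modules in the indecomposable projectives is unitriangular for each of the two quasi-hereditary structures. A unitriangular matrix has only one transversal consisting of nonzero entries, so the two labelings of the projectives agree. In both structures, the standard module with label $\la$ is the image of the corresponding projective in its $\la$-isotypic component over $K$. Hence the standard modules agree. Base change from $\cO$ to $\kk$ finishes the proof.\qed

\section{Koszul duality}\label{sec:koszul}

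In this section we show that the singular condition and the Whittaker condition are exchanged by Koszul duality, when both are present. We regard a field $\kk$ as a graded $R_I$-algebra via $t=1$ and $\hbar=z_i=0$. We write $\cP(I,J)$ and $\cD(I,J)$ for the resulting graded categories.

\subsection{Dualities and tilting objects}

Inversion $\la\mapsto\la^{-1}$ is an order preserving bijection between the labels for $(J,I)$ and those for $(I,J)$.

\begin{definition}
A duality is a triangulated equivalence $\Phi:\cD(J,I)\to\cD(I,J)$ such that $\Phi\circ(1)\cong\sh1\circ\Phi$, and such that $\Phi(\Delta_\la)\cong\Delta_{\la^{-1}}$ and $\Phi(\nabla_\la)\cong\nabla_{\la^{-1}}$ for all $\la$.
\end{definition}

The inverse of a duality is a duality. We rely on the following result.

\begin{theorem}[{\cite[Theorem 1.2]{AMRW19}}]\label{thm:AMRW}
There is a duality for $I=J=\emptyset$.
\end{theorem}

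Here we apply \cite{AMRW19} to the affine root datum with lattice $\Z^N$. It is self-dual and satisfies Demazure surjectivity over $\Z$, so there is no condition on $\kk$. Its parity complexes are identified with bimodules by \cite{RW18,Abe21}. We have composed the equivalence of \cite{AMRW19} with inversion, and extended it to all components of $W$ by twisting with $\omega$.

An object $X$ of $\cD(I,J)$ is \emph{mixed tilting} if
\[
\Hom(\Delta_\la,X\sh n[m])=0=\Hom(X,\nabla_\la\sh n[m])\qquad\text{for all $\la,n$ and all }m\ne0 .
\]
Equivalently, $X$ is an iterated extension of objects $\Delta_\la\sh n$, and also of objects $\nabla_\la\sh n$. A duality sends objects of $\cP(J,I)$ to mixed tilting objects. If $X,Y$ are mixed tilting, then $\Hom(X,Y[m])=0$ for $m\ne0$, and
\begin{equation}\label{eq:dim}
\dim\Hom(X,Y)=\sum_{\la,n}(X:\Delta_\la\sh n)\,(Y:\nabla_\la\sh n).
\end{equation}
For $X,Y\in\cP(I,J)$ the same formula holds with $(n)$ in place of $\sh n$.

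\begin{lemma}\label{lem:perverse}
For $m<0$ we have $\Hom(\Delta_\ka,\Delta_\la\sh n[m])=0=\Hom(\nabla_\la,\nabla_\ka\sh n[m])$.
\end{lemma}

\begin{proof}
We prove the first equality; the second is proved by exchanging $\Delta$ and $\nabla$. In $K^b(\cH^J)$, let $\mathcal G$ be the class of iterated extensions of the objects $\pi\nabla_y\sh n[m]$, where $m\le0$ and $y$ is minimal in $yW_J$. We claim that $\Delta_s\mathcal G\subset\mathcal G$.

If $sy<y$, then $\Delta_s\pi\nabla_y=\pi\nabla_{sy}$. If $sy\in yW_J$, then \eqref{eq:push} gives $\Delta_s\pi\nabla_y=\pi\nabla_y(-1)=\pi\nabla_y\sh1[-1]$. In the remaining case $sy>y$ is minimal in its coset. We then use \eqref{eq:tri}, by which $\Delta_s$ is an iterated extension of $\nabla_s$, $R\sh{-1}$ and $R\sh1[-1]$.

Thus $\pi\Delta_w\in\mathcal G$ for all $w$. By \eqref{eq:whit} and Proposition~\ref{prop:singular}, the image of $\pi\nabla_y$ in $\cD(I,J)$ is zero or of the form $\nabla_\ka\sh n$. So $\Delta_\la$ is an iterated extension of objects $\nabla_\ka\sh n[m]$ with $m\le0$, and the lemma follows.
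\end{proof}

\begin{lemma}\label{lem:pushtilt}
The functor $\pi:\cD(I,\emptyset)\to\cD(I,J)$ preserves mixed tilting objects, and it is full on them.
\end{lemma}

\begin{proof}
Let $X$ be mixed tilting. By Proposition~\ref{prop:singular}, $\pi X$ is an iterated extension of objects $\Delta_\la\sh n[-r]$ with $r\ge0$, and also of objects $\nabla_\la\sh n[r]$ with $r\ge0$. The first description shows that $\Hom(\pi X,\nabla_\ka\sh n[m])=0$ for $m>0$. The second, together with Lemma~\ref{lem:perverse}, shows the same for $m<0$. The other vanishing is symmetric.

Let $Y$ also be mixed tilting. The map $\Hom(X,Y)\to\Hom(\pi X,\pi Y)=\Hom(X,YB_J(l_J))$ is induced by the unit $R\to B_J(l_J)$. By \eqref{eq:BJ}, the cone $C$ of the unit is an iterated extension of the objects $\nabla_u\sh{-l(u)}[l(u)]$ with $1\ne u\in W_J$.

Right multiplication by $\nabla_s$ preserves the class of iterated extensions of the $\nabla_y\sh n[m]$ with $y\in\IW$ and $m\ge0$. For $ys>y$ this is clear. For $ys<y$ it holds because $\nabla_s$ is an iterated extension of $\Delta_s$, $R\sh1$ and $R\sh{-1}[1]$. Hence $YC$ is an iterated extension of objects $\nabla_y\sh n[m]$ with $m\ge1$. So $\Hom(X,YC)=0$, and the map is surjective.
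\end{proof}

\subsection{Exchanging $I$ and $J$}

\begin{theorem}\label{thm:koszul}
For all $I$ and $J$ there is a duality $\cD(J,I)\to\cD(I,J)$.
\end{theorem}

\begin{proof}
We construct it from a given duality $\Phi_0:\cD(\emptyset,I)\to\cD(I,\emptyset)$. This suffices. Indeed, for $I=\emptyset$ we may take $\Phi_0$ from Theorem~\ref{thm:AMRW}, and the inverses of the resulting dualities provide $\Phi_0$ for every $I$.

Let $\rho:\cD(\emptyset,I)\to\cD(J,I)$ be the quotient functor. Let $x$ be minimal in $xW_I$, and write $x=uw$ with $u\in W_J$, with $w$ minimal in $\la=W_JxW_I$, and with $l(x)=l(u)+l(w)$. By \eqref{eq:whit} and Proposition~\ref{prop:singular}, the standard object of $xW_I$ is sent
\[
\text{to }\Delta_\la\sh{-l(u)}\text{ by }\rho,\qquad\text{and to }\Delta_{\la^{-1}}(-l(u))\text{ by }\pi\Phi_0 .
\]
Both images vanish if $\la$ is not a label. Thus, on Grothendieck groups, $\pi\Phi_0$ is $\rho$ followed by the isomorphism $[\Delta_\la(n)]\mapsto[\Delta_{\la^{-1}}\sh n]$. The same argument applies to costandard objects.

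Let $M\in\cP(\emptyset,I)$. Then $\rho M$ lies in $\cP(J,I)$, and $\pi\Phi_0M$ is mixed tilting by Lemma~\ref{lem:pushtilt}. Their multiplicities can be read off in the Grothendieck groups, so
\begin{equation}\label{eq:mult}
\begin{aligned}
(\rho M:\Delta_\la(n))&=(\pi\Phi_0M:\Delta_{\la^{-1}}\sh n),\\
(\rho M:\nabla_\la(n))&=(\pi\Phi_0M:\nabla_{\la^{-1}}\sh n).
\end{aligned}
\end{equation}
In particular $\pi\Phi_0$ kills the objects $B_sM$ with $s\in J$. It therefore induces an additive functor $\Phi$ from $\cP(J,I)$ to the mixed tilting objects of $\cD(I,J)$, which takes $(1)$ to $\sh1$. This functor is full by Lemma~\ref{lem:pushtilt}. By \eqref{eq:dim} and \eqref{eq:mult} the Hom-spaces have equal dimensions, so it is fully faithful.

By \eqref{eq:mult}, $\Phi(E_\la)$ is isomorphic to $\Delta_{\la^{-1}}$ modulo lower labels. So the image of $\Phi$ generates $\cD(I,J)$. It lies in the heart of the $t$-structure defined by the objects $\Delta_\ka\sh n$, and it has no self-extensions in nonzero degrees. The realization functor (see \cite[\S2]{AMRW19}) therefore extends $\Phi$ to an equivalence $K^b(\cP(J,I))\to\cD(I,J)$ which takes $(1)$ to $\sh1$.

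This equivalence matches the subcategories attached to ideals of labels. The object $\Delta_\la$ is the unique object of $\cD_{\le\la}$ which is left orthogonal to $\cD_{<\la}$ and isomorphic to $E_\la$ modulo $\cD_{<\la}$. Hence $\Phi(\Delta_\la)\cong\Delta_{\la^{-1}}$, and similarly $\Phi(\nabla_\la)\cong\nabla_{\la^{-1}}$.
\end{proof}

\section{Blocks and level-rank duality}\label{sec:blocks}

In this section we decompose the equivalence of Theorem~\ref{thm:satake} for a parameter of finite period, and we deduce the level-rank duality.

\subsection{The algebras $A(\nu,\mu,d)$}

Given a type $(\nu,\mu,d)$ with $N\ge3$, define $I_\nu$ and $J_\mu$ by
\[
W_{I_\nu}=\fS_{\nu_1}\times\dots\times\fS_{\nu_\ell},\qquad
W_{J_\mu}=\fS_{\mu_e}\times\dots\times\fS_{\mu_1}.
\]
Give the bead $w(r)$ the color $i$ if $r$ belongs to the factor $\fS_{\mu_i}$. The abaci of type $(\nu,\mu,d)$ are then the polynomial labels of total height $d$. For this ideal $\Omega$, in the graded setting of Section~\ref{sec:koszul}, we put
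\[
A(\nu,\mu,d)=A_\Omega,\qquad\cD(\nu,\mu,d)=\cD_\Omega=D^b(\gmod A(\nu,\mu,d)).
\]
By Lemma~\ref{lem:hw}(2), the standard modules of this algebra are the objects $\nabla_\la$.

\begin{theorem}\label{thm:transpose}
There is an equivalence $\cD(\nu,\mu,d)\to\cD(\mu,\nu,d)$ which takes $(1)$ to $\sh1$. It sends the objects $\Delta$ and $\nabla$ of an abacus to those of the transposed abacus.
\end{theorem}

\begin{proof}
Compose the duality of Theorem~\ref{thm:koszul} with the equivalence induced by the diagram automorphism $b\mapsto N+1-b$. If $w(r)=i+Nh$, then the resulting element of $W$ sends $N+1-i$ to $N+1-r+Nh$. So the pair $(I_\nu,J_\mu)$ becomes $(I_\mu,J_\nu)$, the heights are preserved, and columns and colors are exchanged.
\end{proof}

\subsection{Decomposition at a root of unity}

\begin{theorem}\label{thm:blocks}
Let $\sigma$ be a parameter over $\kk$ of period $e$. Let $\nu$ be separated, and put $u_j=\sigma^{\nu_j-1}(o)$. Then $\Sc_n(\sigma,\bfu)$ is Morita equivalent to the product of the algebras $A(\nu,\mu,d)$ over the types whose multipartitions have size $n$. The Weyl module $W^\la$ corresponds to the standard module of the abacus of $\la$.
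\end{theorem}

\begin{proof}
By Theorem~\ref{thm:satake} we must describe $\cP_\kk(I_\nu,J_0)$ at the point $z_1=\dots=z_N=o$. We first specialize $t$ and $\hbar$, and complete the left action to $\hat R=\kk[[z_1-o,\dots,z_N-o]]$. Morphisms are then bimodule maps which respect the generic decompositions indexed by $W$, or by $W/W_J$ in the singular case. (In the degenerate case, setting $\hbar=1$ amounts to inverting $\hbar$ and taking degree zero.)

A root $z_b-z_{b'}$ is a unit of $\hat R$ unless $h(b)\equiv h(b')\pmod e$. If this congruence holds, call $b$ and $b'$ \emph{linked}. Let $\tau$ be the injective endomorphism of $W=\Z^N\rtimes\fS_N$ which multiplies translations by $e$. The reflections in $\tau(W)$ are those which exchange linked integers. The $\tau(s)$ with $s$ simple are those which exchange consecutive members of a linkage class. Since $\sigma^e=1$, the group $\tau(W)$ acts on $\hat R$ by permuting the variables $z_i-o$. This is the completed realization with $t=1$ and $\hbar=0$.

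Call $x\in W$ \emph{distinguished} if $x^{-1}$ is increasing on each linkage class. Let $x$ be distinguished and $s=s_i$. There are two cases.
\begin{itemize}
\item If $x(i)$ and $x(i+1)$ are not linked, then $xs$ is distinguished and $R_xB_s\cong R_x\oplus R_{xs}$ over $\hat R$.
\item If they are linked, they are consecutive in their class. Then $xsx^{-1}=\tau(s')$ for a simple $s'$, and $R_xB_s\cong B_{\tau(s')}R_x$.
\end{itemize}
So every $B_{\underline w}$ becomes a sum of objects $B'R_x$, where $x$ is distinguished and $B'$ is a product of bimodules $B_{\tau(s')}$.

Conversely, all such objects occur as summands. Indeed, the prefixes of a reduced word for a distinguished $x$ are distinguished, so the first case lets us pass from $R$ to $R_x$ and back. Moreover every $\tau(s')$ arises in the second case, with $x=1$ or $x=\tau(\omega)$.

The object $\pi(B'R_x)$ depends on $x$ only through $x\fS_N$, that is, through the heights $h_i$ of the beads $i+Nh_i$ of $x$. If $x$ is distinguished, then $h_1\ge\dots\ge h_N\ge h_1-e$. The element $\tau(\omega)$ sends this vector to $(h_N+e,h_1,\dots,h_{N-1})$. Hence
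\[
x\fS_N=\tau(\omega)^mx_\mu\fS_N
\]
for some $m$ and $\mu$. Here $x_\mu$ is the translation whose heights are weakly decreasing, with $\mu_i$ of them equal to $i-1$ for $1\le i\le e$. It is distinguished, and the stabilizer of $x_\mu\fS_N$ in $\tau(W)$ is $W_{J_\mu}$. Different $\mu$ give different $\tau(W)$-orbits, so there are no morphisms between the corresponding objects.

Put $M=B'R_{\tau(\omega)^m}$, and now let $h_i$ be the heights of $x_\mu$. A symmetric polynomial $f$ acts on $\pi(MR_{x_\mu})$ as $f(\sigma^{h_1}z_1,\dots,\sigma^{h_N}z_N)$ acts on $M$. The points $o,\sigma(o),\dots,\sigma^{e-1}(o)$ are distinct. So by Hensel's lemma these elements are dense in $\hat R^{W_{J_\mu}}$. It follows that
\[
\pi_{J_\mu}M\longmapsto\pi_{J_0}(MR_{x_\mu})
\]
is fully faithful. Thus the completed category $\cH^{J_0}$ is the direct sum over $\mu$ of the completed categories $\cH^{J_\mu}$ for $t=1$, $\hbar=0$. The decomposition commutes with left multiplication by $B_s$ for $s\in I_\nu$. Passing to Whittaker quotients and to $\kk$, we find that $\cP_\kk(I_\nu,J_0)$ is the sum of the categories $\cP(I_\nu,J_\mu)$ with their gradings forgotten.

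It remains to match the labels. The map $w\mapsto\tau(w)x_\mu$ sends a bead $(h,j,i)$ to a bead of height $eh+i-1$ in column $j$, as in \S\ref{ss:abaci}. It preserves the Bruhat order, because $x_\mu$ is distinguished. Let $w$ be minimal in the abacus of $\la$. The image of $\pi B_{\underline w}$ is generically supported on the cosets of elements $\le\tau(w)x_\mu$. Hence the indecomposable object of that abacus is sent to some $E_{f(\la)}$ with $f(\la)\le\la$. The map $f$ is injective and principal ideals are finite, so $f$ is the identity. Finally, refining the order of a quasi-hereditary algebra does not change its standard modules.
\end{proof}

Increasing one $\nu_j$ by $e$, by filling in a layer of column $j$, adds $1$ to every $\mu_i$. For an ample type this changes neither $\bfu$ nor the set of multipartitions. So Theorem~\ref{thm:blocks} also confirms the definition of $B_\sigma(\nu,\mu,d)$ for all ample types. Theorem~\ref{thm:D} is now proved.

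\subsection{Scopes equivalences}

In general $\nu$ and $\mu$ cannot both be separated. We therefore need to change one of them without changing the category.

For an abacus, let $c_{ji}$ be the number of beads of column $j$ and color $i$. Put
\[
\bar c_{ji}=\frac{\nu_j}e+\frac{\mu_i}\ell-\frac N{e\ell},\qquad
\epsilon=d-\sum_{j,i}\binom{c_{ji}}2\ \ge0 .
\]
Expanding the squares in the following formula gives \eqref{eq:Q}:
\begin{equation}\label{eq:Qpos}
Q=2\epsilon+\sum_{j,i}(c_{ji}-\bar c_{ji})^2 .
\end{equation}
In particular $Q\ge0$ for the type of any abacus. Also, $Q$ is unchanged when we fill in a layer of one column or of one color.

Call an equivalence \emph{strict} if it commutes with $(1)$ and sends the objects $\Delta_\la,\nabla_\la$ to objects $\Delta_{\la'},\nabla_{\la'}$, with no shifts.

\begin{lemma}\label{lem:scopes}
Let $e\ge2$. Each of the following bijections $\la\mapsto\la'$ of abaci is induced by a strict equivalence $\cD(\nu,\mu,d)\to\cD(\nu,\mu',d')$. Both preserve $Q$.
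\begin{enumerate}
\item The exchange of the colors $i$ and $i+1$, where $i<e$, provided that $|\mu_i-\mu_{i+1}|\ge\ell Q/2$.
\item The exchange of the places $(h,j,e)$ and $(h+1,j,1)$ for all $h\ge0$ and all $j$, provided that $k=\mu_e-\mu_1+\ell\ge\ell Q/2$. Here $\mu'=(\mu_e+\ell,\mu_2,\dots,\mu_{e-1},\mu_1-\ell)$ and $d'=d+k$, and we assume that every abacus of either type contains all the beads $(0,j,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The invariance of $Q$ follows from \eqref{eq:Q}. In (1) we may assume that $k=\mu_i-\mu_{i+1}\ge0$. Call the moves $(h,j,i)\to(h,j,i+1)$ in (1), and $(h,j,e)\to(h+1,j,1)$ in (2), \emph{forward}. By \eqref{eq:Q}, moving one bead backward to an empty place would give an abacus with invariant $Q-(2k+2)/\ell<0$. This contradicts \eqref{eq:Qpos}. So exactly $k$ beads of $\la$ can move forward to empty places, and moving all of them gives $\la'$.

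Let $r=0$ in (1) and $r=k$ in (2), and consider the functor
\[
G(M)=\pi_{J_{\mu'}}\big((\pi^*_{J_\mu}M)R_{\omega^r}\big).
\]
Put $J''=J_\mu\cap\omega^rJ_{\mu'}\omega^{-r}$. The ring $R$ is free over $R^{J''}$ with palindromic graded rank. Hence $G$ is a sum of $|W_{J''}|$ shifts of a functor $F$, and we may normalize $F$ so that the multiset of shifts is symmetric about $0$.

By \eqref{eq:BJ} and Proposition~\ref{prop:singular}, the standard objects in $G\Delta_\la$ come from moving $k$ beads forward without collisions. So $G\Delta_\la$ is filtered by $|W_{J''}|$ grading shifts of $\Delta_{\la'}$. Likewise $G\nabla_\la$ is filtered by copies of $\nabla_{\la'}$ with the opposite shifts. Therefore $F\Delta_\la\cong\Delta_{\la'}(a)$ and $F\nabla_\la\cong\nabla_{\la'}(-a)$ for some integer $a=a_\la$.

The cone of $F\,\can_\la$ is built from shifts of objects $\Delta_{\ka'}$ with $\ka'\ne\la'$. It thus has no maps to shifts of $\nabla_{\la'}$, and so $F\,\can_\la\ne0$. Proposition~\ref{prop:singular} now forces $a=0$, and shows that $F$ is bijective on all the spaces $\Hom^\bullet(\Delta_\la,\nabla_\ka)$. The $\Delta$'s generate both categories, and so do the $\nabla$'s. Hence $F$ is an equivalence.
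\end{proof}

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}\label{ss:proofA}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take two colors $i<i'$. Use Lemma~\ref{lem:scopes}(1) to bring them to the first and last places, apply Lemma~\ref{lem:scopes}(2), and use (1) again to restore the increasing order. The net effect is to replace $\mu_i$ by $\mu_i-\ell$ and $\mu_{i'}$ by $\mu_{i'}+\ell$, while $\la^\dagger$ is unchanged. The inequalities in the lemma hold as long as the old and the new sequence both satisfy \eqref{eq:gaps}.

Do this many times for the pair $(1,e)$, then fewer times for $(2,e-1)$, and so on. We reach a sequence $\mu'\equiv\mu\pmod\ell$ whose consecutive differences are at least $2n^\dagger$. In the same way, starting from $\cD(\mu,\nu,d)$, we reach $\nu'\equiv\nu\pmod e$ with consecutive differences at least $2n$, without changing $\la$.

Only finitely many types occur in this process. By \eqref{eq:Qpos} we have $c_{ji}\ge\bar c_{ji}-\sqrt Q$, and the place $(0,j,i)$ can be empty only if $c_{ji}\le\epsilon\le Q/2$. Adding a layer increases each $\bar c_{ji}$ by one, and changes neither $B$ nor $B^\dagger$. So, after adding enough layers at the start, the hypothesis on height $0$ in Lemma~\ref{lem:scopes}(2) holds at every step, and $\nu'$ and $\mu'$ are separated.

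We obtain a chain of equivalences
\[
\cD(\mu',\nu,d'')\to\cD(\nu,\mu',d'')\cong\cD(\nu,\mu,d)\to\cD(\mu,\nu,d)\cong\cD(\mu,\nu',d')\to\cD(\nu',\mu,d').
\]
The three arrows come from Theorem~\ref{thm:transpose}, and the other two equivalences are strict. Each arrow exchanges $(1)$ and $\sh1$, so the composite $\Phi$ takes $(1)$ to $\sh1=(-1)[1]$. By Theorem~\ref{thm:blocks}, the algebras $A(\mu',\nu,d'')$ and $A(\nu',\mu,d')$ are graded versions of $B^\dagger$ and $B$, and their objects $\nabla$ are graded Weyl modules. Following the labels along the chain gives $\Phi(W^{\la^\dagger})\cong W^\la$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The block $B$ occurs in $B_\sigma(\nu,\mu,d)$ for some ample type. Increasing the $\nu_j$ by multiples of $e$, we may assume that the first inequality in \eqref{eq:gaps} holds.

For $e\ge2$, the cyclotomic Schur algebras carry a categorical action of $\widehat{\mathfrak{sl}}_e$; see \cite{Wad14,EL17}. By \cite[Theorem 6.4]{CR08}, weight spaces in one orbit of the affine Weyl group are derived equivalent. After adding layers, the simple reflections act on types by the two moves of Lemma~\ref{lem:scopes}, now without any inequality. These moves preserve $Q$, and they can make $\mu$ increasing with arbitrarily large differences. So we may assume that \eqref{eq:gaps} holds.

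Let $\Phi$ be as in Theorem~\ref{thm:A}. It matches $B$ with a block $B_0^\dagger$ of $B^\dagger$. Let $\mathbf T$ be the complex $\Phi(B_0^\dagger)$ with its grading forgotten. It generates $D^b(B)$, and
\[
\bigoplus_m\Hom(\mathbf T,\mathbf T[m])=\End^\bullet(\Phi B_0^\dagger)\cong\End^\bullet(B_0^\dagger)=B_0^\dagger .\qedhere
\]
\end{proof}

\end{document}
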